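\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\renewcommand\P{{\mathbb P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\Bif{\operatorname{Bif}}
\newcommand\Lyap{\operatorname{Lyap}}
\newcommand\dist{\operatorname{dist}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}

\begin{document}

\title[Rigidity of bifurcation loci]{Rigidity of Bifurcation Loci: Holomorphic Families of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic family of complex polynomials is determined, up to algebraic correspondence, by any non-empty open piece of its bifurcation locus. The parameter space may have any dimension, and nothing is assumed about the bifurcation currents. It follows that, in every degree, the only local biholomorphic symmetries of the bifurcation locus in the space of polynomials are those induced by conjugation. In degree $2$ this is Luo's theorem on the Mandelbrot set. The main step holds for rational maps whose Julia sets are not circles or arcs: two marked points which share a single capture component near one of its boundary points are dynamically related.
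\end{abstract}

\maketitle

\section{Introduction}

An old problem in complex dynamics asks how much of a dynamical system can be recovered from the fractal which it produces. For Julia sets a good deal is known. Levin \cite{Levin} showed that, outside some exceptional cases, a Julia set has only finitely many local symmetries of a given size. Dujardin, Favre and Gauthier \cite{DFG}, and then Ji and Xie \cite{JX}, gave conditions under which a local isomorphism between two Julia sets extends to an algebraic correspondence.

The same problem can be posed in parameter space. Let $f=(f_t)_{t\in\Lambda}$ be a holomorphic family of rational maps, and let $\Bif(f)\subset\Lambda$ be its bifurcation locus. These sets have much in common with one another, since by McMullen's theorem \cite{McMullen} they all contain quasiconformal copies of boundaries of generalized Mandelbrot sets. Their conformal geometry is more rigid. Ghioca, Krieger and Nguyen \cite{GKN} proved that the boundary of the Mandelbrot set is not the Julia set of a polynomial, and Luo \cite{Luo} proved that it has no local conformal symmetry other than the identity. Favre and Gauthier \cite[\S7.3]{FG} raised the problem of characterizing families with marked points which have the same bifurcation measure, or the same bifurcation locus.

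In this article we show that every family of polynomials is determined by an arbitrarily small piece of its bifurcation locus. Two rational maps $f$ and $g$ are \emph{intertwined} if there are integers $n,m\ge1$ and an irreducible curve $Z\subset\P^1\times\P^1$, dominating both factors, such that $(f^n\times g^m)(Z)=Z$. A property holds for \emph{very general} $t$ if it holds outside a countable union of proper analytic subsets.

\begin{theorem}\label{main}
Let $f$ and $g$ be holomorphic families of polynomials, of degrees $d\ge2$ and $\delta\ge2$, parametrized by a connected complex manifold $\Lambda$. Assume that $\Bif(f)\ne\emptyset$. The following are equivalent:
\begin{itemize}
\item[(1)] there is an open set $U\subset\Lambda$ with $\Bif(f)\cap U=\Bif(g)\cap U\neq\emptyset$;
\item[(2)] $\Bif(f)=\Bif(g)$;
\item[(3)] $f_t$ and $g_t$ are intertwined for very general $t\in\Lambda$.
\end{itemize}
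If these conditions hold, then $d$ and $\delta$ are multiplicatively dependent.
\end{theorem}

The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are easy, and our work goes into (1)$\Rightarrow$(3). We record two consequences. Let $\cP_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d$, and let $\Bif_d$ be its bifurcation locus.

\begin{cor}\label{moduli}
Let $U\subset\cP_d$ be a connected open set meeting $\Bif_d$, and let $\sigma:U\to\cP_d$ be an injective holomorphic map with $\sigma^{-1}(\Bif_d)=U\cap\Bif_d$. Then there is a $(d-1)$-st root of unity $\zeta$ such that $\sigma(P)(z)=\zeta^{-1}P(\zeta z)$ for all $P\in U$.
\end{cor}

\begin{cor}\label{not julia}
Let $f$ be a holomorphic family of polynomials over a Riemann surface. No conformal map takes a non-empty open piece of $\Bif(f)$ onto an open piece of the Julia set of a rational map.
\end{cor}

For $d=2$, Corollary~\ref{moduli} is the theorem of \cite{Luo}. The proof there recognizes certain Misiurewicz parameters from the topology of the Mandelbrot set, and no such description is available in general. Gauthier and Vigny \cite{GV} bounded the number of local symmetries of the bifurcation \emph{measure} on curves containing infinitely many postcritically finite polynomials. They deduced that the bifurcation locus of such a family over $\C$ is not the Julia set of a polynomial. Recently Bianchi and He \cite{BH} proved that two marked points of one holomorphic family of non-exceptional rational maps are dynamically related if their activity \emph{currents} are proportional and non-zero on an open set. In Theorem~\ref{main} we are given only the supports of the currents, and the two families are not assumed to have anything else in common.

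We deduce Theorem~\ref{main} from a statement about rational maps. A \emph{pair} $(f,a)$ consists of a holomorphic family $f$ of rational maps of degree at least $2$ over $\Lambda$ and a holomorphic map $a:\Lambda\to\P^1$. Suppose that $f_t$ has an attracting cycle which depends holomorphically on $t$ in a connected open set $U\subset\Lambda$, and let $\cB_t$ be its full basin. A \emph{capture component} of $(f,a)$ in $U$ is a connected component of the open set
$$\Omega=\{t\in U:\ a(t)\in\cB_t\}.$$
We say that pairs $(f,a)$ and $(g,b)$ of degrees $d$ and $\delta$ are \emph{dynamically related} if there are integers $n,m,q\geq1$ with $d^n=\delta^m$ such that, for every $t\in\Lambda$, the forward orbit of $(a(t),b(t))$ under $f_t^n\times g_t^m$ lies on a curve of bidegree $(q,q)$. Finally, a Julia set is \emph{smooth} if it is a circle or an arc of a circle.

\begin{theorem}\label{capture}
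Let $(f,a)$ and $(g,b)$ be pairs over a connected complex manifold $\Lambda$, let $U\subset\Lambda$ be a connected open set, and let $W\ne U$ be a capture component in $U$ of both pairs. Assume that the parameters $t\in U\cap\partial W$ for which $J(f_t)$ is smooth lie in a countable union of proper analytic subsets of $U$. Then $(f,a)$ and $(g,b)$ are dynamically related.
\end{theorem}

The pairs $(z^2,t)$ and $(z^3,t)$ show that smooth Julia sets must be excluded. For a family of polynomials, let $\cM(f,a)$ be the set of $t$ for which the orbit of $a(t)$ is bounded.

\begin{cor}\label{marked}
Let $(f,a)$ and $(g,b)$ be polynomial pairs over $\Lambda$, with $a,b:\Lambda\to\C$. Assume that some $f_t$ is conjugate neither to $z^d$ nor to a Chebyshev polynomial $\pm T_d$. If $\cM(f,a)$ and $\cM(g,b)$ agree near one point of $\partial\cM(f,a)$, then the two pairs are dynamically related.
\end{cor}

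For the families $z^d+t$ and $z^\delta+t$ this gives, from a local hypothesis, the multiplicative dependence of degrees asked about in \cite[\S7.3]{FG}. We do not prove Theorem~\ref{main} for all families of rational maps, where we do not know how to find a common capture component. Corollary~\ref{hyperbolic} treats rational families with a common hyperbolic component.

The proof of Theorem~\ref{capture} has three ingredients. The first is a form of Tan Lei's similarity \cite{Tan} between parameter space and dynamical plane, valid at every boundary point which is well accessible from $W$. Accessibility depends only on the set $W$, so we can rescale both pairs at the same parameters and the same scales. The limit is a local map between two Julia sets which is controlled on one side only. The second ingredient is that such maps are isolated and algebraic. Here we adapt Levin's argument \cite{Levin} and the globalization of conjugacies in \cite{BE,Inou}; see also \cite{DFG,JX}. The third is an expansion argument which places the marked points exactly on an invariant curve for uncountably many parameters. A step of this kind, at typical parameters for the bifurcation measure, also occurs in \cite{BH}. To reach Theorem~\ref{main}, we use external rays and the maximum principle to show that two polynomial families with the same bifurcation locus share a component of their escape loci.

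\section{Preliminaries}

In this section we fix notation and collect the known results which we use. We refer to \cite{Milnor} for the basic theory of iteration. We write $\D$ for the unit disk and $\mu_f$ for the measure of maximal entropy of a rational map $f$. Distances and derivatives on $\P^1$ are spherical, and convergence of maps is locally uniform.

\subsection{Bifurcation measures}

The following facts can be found in \cite{DeMarco,DF}. A holomorphic family $f$ of degree $d$ has a Green current $\widehat T$ on $\Lambda\times\P^1$. It is a positive closed $(1,1)$-current with continuous local potentials, and its slice over $t$ is $\mu_{f_t}$. Thus a holomorphic map $(\theta,\psi):\D\to\Lambda\times\P^1$ defines a measure $(\theta,\psi)^*\widehat T$ without atoms, which depends weakly continuously on $(\theta,\psi)$. If $\theta\equiv t$ and $\psi$ is non-constant, this measure is $\psi^*\mu_{f_t}$, and its support is $\psi^{-1}(J(f_t))$.

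For a pair $(f,a)$ put $a_n(t)=f_t^n(a(t))$. The point $a$ is \emph{active} at $t$ if $(a_n)$ is not normal near $t$. When $\Lambda$ is a disk, the measure $\mu_a=(\id,a)^*\widehat T$ is supported on the active parameters, so it vanishes on capture components. It satisfies
\begin{equation}\label{invariance}
(\theta,a_n\circ\theta)^*\widehat T=d^n\,\theta^*\mu_a .
\end{equation}

Wherever the critical points can be marked holomorphically, $\Bif(f)$ is the set where one of them is active. By \cite{DeMarco}, it is also the support of $dd^c\Lyap(f_t)$, where the Lyapunov exponent $\Lyap(f_t)=\int\log\|Df_t\|\,d\mu_{f_t}$ is continuous and plurisubharmonic in $t$. In particular, no non-empty open piece of $\Bif(f)$ lies in a proper analytic subset. For polynomials, let $G_{f_t}$ be the escape-rate function. Then $G_{f_t}(a(t))$ is continuous and plurisubharmonic, and $a$ is active exactly on the boundary of the set where this function is positive.

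\subsection{Normal families}

Zalcman's lemma \cite{Zalcman} says that if a sequence of holomorphic maps $\psi_k:\D\to\P^1$ is not normal near $z_0$, then a subsequence of $\psi_k(z_k+r_kz)$ converges to a non-constant map $\C\to\P^1$, for suitable $z_k\to z_0$ and $r_k\to0$.

\begin{lemma}\label{normal}
Let $(\theta_k,\psi_k):\D\to\Lambda\times\P^1$ be holomorphic maps, with $\theta_k$ converging to a constant $t_*$. If every $(\theta_k,\psi_k)^*\widehat T$ has mass at most $1/2$, then $(\psi_k)$ is normal.
\end{lemma}

\begin{proof}
Otherwise Zalcman's lemma gives a non-constant $\chi:\C\to\P^1$ such that $\chi^*\mu_{f_{t_*}}$ has mass at most $1/2$. But $\chi$ omits at most two points and $\mu_{f_{t_*}}$ has no atoms, so this mass is at least $1$.
\end{proof}

We also need the following case of Ahlfors' islands theorem \cite{Ahlfors}. If $\phi$ is a non-constant entire function and $D_1,D_2$ are bounded Jordan domains with disjoint closures, then $\phi$ maps some bounded domain properly onto $D_1$ or onto $D_2$.

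\subsection{Intertwined maps}

\begin{lemma}\label{curve}
Let $f$ and $g$ be rational maps of degrees $d,\delta\ge2$, and assume that $f$ has an attracting cycle. Let $Z$ be an irreducible curve, dominating both factors, which is invariant under $f^n\times g^m$. Then $d^n=\delta^m$ and
$$\Lyap(f)/\log d=\Lyap(g)/\log\delta.$$
For every non-constant holomorphic map $(\phi,\psi):\D\to Z$, the measure $\psi^*\mu_g$ is a positive multiple of $\phi^*\mu_f$.
\end{lemma}

\begin{proof}
Let $h$ be the map induced on the normalization of $Z$, and let $\pi_1,\pi_2$ be the projections. From $\pi_1\circ h=f^n\circ\pi_1$ and $\pi_2\circ h=g^m\circ\pi_2$ we get $\deg h=d^n=\delta^m$. So the genus is at most $1$. In genus $1$ we would have $J(f)=\P^1$; hence $h$ is a rational map.

The measures $\pi_1^*\mu_f$ and $\pi_2^*\mu_g$ have no atoms and are multiplied by $\deg h$ under $h^*$. Thus both are multiples of $\mu_h$, which gives the last assertion. Since $\log\|D\pi_i\|$ is $\mu_h$-integrable, the chain rule gives $n\Lyap(f)=\Lyap(h)=m\Lyap(g)$.
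\end{proof}

By a theorem of Fatou (see \cite{EvS}), a Julia set is smooth as soon as some non-empty relatively open subset of it is an analytic arc. A polynomial with smooth Julia set is conjugate to $z^d$ or to $\pm T_d$. The next result is used only for Corollary~\ref{moduli}.

\begin{theorem}[{\cite[Theorems 3.51 and 3.52]{FG}; see also \cite[\S1.2]{Zhang}}]\label{generic}
For each $d\ge2$ there is a non-empty Zariski open subset of $\cP_d$ in which any two intertwined polynomials are affinely conjugate.
\end{theorem}

\section{Rescaling at the boundary of a capture component}

In this section $(f,a)$ is a pair of degree $d$ over a disk $U\subset\C$, and $W\ne U$ is a capture component in $U$. We construct uncountably many boundary points of $W$ at which $W$ resembles an attracting basin at all small scales.

\subsection{Statement of the rescaling theorem}

A \emph{telescope} for $W$ is a sequence of injective holomorphic maps $\theta_j:\D\to U$, $j\ge0$, of the form $\theta_{j+1}=\theta_j\circ\beta_j$. We require that there be a compact set $E\subset\D$, a domain $V\subset\D$, a compact set $Q\subset V$ and a \emph{base point} $w\in Q$ such that:
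\begin{itemize}
\item[(T1)] $\beta_j(\D)\subset E$ and $\beta_j(w)\in Q$ for all $j$;
\item[(T2)] $\theta_j(V)\subset W$ for all $j$;
\item[(T3)] the point $t_*\in\bigcap_j\theta_j(\D)$ does not belong to $W$.
\end{itemize}
By (T1) and the Schwarz--Pick lemma, the diameters of the sets $\theta_j(\D)$ decay exponentially. So the \emph{center} $t_*$ is well defined. It lies in $U\cap\partial W$, hence not in $\Omega$. Note that the definition does not mention the dynamics.

Telescopes always exist. Take $s\in W$ close to $U\cap\partial W$, let $t_*$ be a point of $\partial W$ nearest to $s$, and put
\begin{equation}\label{tangent}
\theta_j(z)=t_*+2^{-j}(s-t_*)z .
\end{equation}
Here $E=\{|z|\le\frac12\}$, $V=\{|z-\frac12|<\frac12\}$, $w=\frac12$ and $Q=\{\frac14,\frac12\}$.

Next let $R$ be a single rational map, and let $\cB$ be the basin of an attracting cycle. A \emph{window} $(D,w)$ is a round disk $D\subset\P^1$ meeting $J(R)$, together with a point $w\in D\cap\cB$. We write $A(D,w)$ for the component of $D\cap\cB$ containing $w$. A \emph{copy} of $(D',w')$ in $(D,w)$, of exponent $n\geq0$, is a holomorphic map $\iota:D'\to D$ with relatively compact image, such that
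$$R^n\circ\iota=\id\quad\text{and}\quad\iota(w')\in A(D,w).$$
A copy maps $A(D',w')$ into $A(D,w)$, so compositions of copies are copies. A \emph{horseshoe} $(D,w,\alpha_0,\alpha_1)$ is a window with two copies $\alpha_0,\alpha_1$ of itself, of the same exponent, whose images have disjoint closures.

\begin{theorem}\label{cantor}
After conjugating $(f,a)$ by a fixed M\"obius transformation, there are integers $n,N\geq1$ with the following property. For every $u\in\{0,1\}^{\N}$ there is a telescope $(\theta_j)$ for $W$, with base point $w$ and center $t_u$, and there is a horseshoe $(\D,w,\alpha_0,\alpha_1)$ of exponent $N$ for $f_{t_u}$ and $\cB_{t_u}$, such that
$$a_{n+Nj}\circ\theta_j=\id\ \text{ for all $j$},\qquad \beta_j-\alpha_{u_j}\to0\ \text{ uniformly on $\D$}.$$
Moreover, the map $u\mapsto t_u$ is injective.
\end{theorem}

The proof is given in Subsection~\ref{cantor proof}.

\subsection{Limits along a telescope}

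Fix $t_*\in U$. Choose a small disk $U_*$ around $t_*$ and neighborhoods $P\Subset P'$ of the attracting cycle of $f_{t_*}$, such that $f_t(P')\subset P$ and $P'\subset\cB_t$ for all $t\in U_*$. We also ask that three repelling periodic points move holomorphically, and stay distinct, near $\overline{U_*}$. For $t\in\Omega\cap U_*$, let $\mathbf n(t)$ be the least $n$ with $a_n(t)\in P$.

\begin{lemma}\label{entry}
Let $Q$ be a compact subset of a domain $V\subset\C$. There is a constant $C$, independent of the marked point $a$, such that
$$|\mathbf n(\theta(z))-\mathbf n(\theta(z'))|\le C$$
for all holomorphic maps $\theta:V\to\Omega\cap U_*$ and all $z,z'\in Q$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is connected. The maps $a_n\circ\theta$ avoid the three moving repelling points. By Montel's theorem they are equicontinuous on $Q$, uniformly in $a$, $n$ and $\theta$. So there is $\rho>0$ such that, for $z,z'\in Q$ with $|z-z'|<\rho$, the condition $a_n(\theta(z))\in P$ implies $a_n(\theta(z'))\in P'$. The two entry times then differ by at most $1$. Any two points of $Q$ are joined by a bounded number of such steps.
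\end{proof}

\begin{prop}\label{zoom}
Let $(\theta_j)$ be a telescope for $W$ with center $t_*$, and let $C$ be given by Lemma~\ref{entry}. Put $M_j=\mu_a(\theta_j(\D))$ and $\mu=\mu_{f_{t_*}}$.
\begin{itemize}
\item[(1)] We have $M_j>0$, $M_j\to0$ and $\limsup M_{j+1}/M_j\ge d^{-C}$.
\end{itemize}
For large $j$, let $m_j$ be the largest integer with $d^{m_j}M_j\le1/2$, and put $\psi_j=a_{m_j}\circ\theta_j$.
\begin{itemize}
\item[(2)] The sequence $(\psi_j)$ is normal. If $\kappa>0$ and $\psi$ is a limit along indices with $M_{j+1}\ge\kappa M_j$, then $\psi^*\mu(\D)\le1/2$ and $\psi^*\mu(E)\ge\kappa/(2d)$. In particular, $\psi$ is not constant.
\item[(3)] Every non-constant limit $\psi$ of $(\psi_j)$ maps $V$ into $\cB_{t_*}$.
\end{itemize}
\end{prop}

\begin{proof}
Put $s_j=\theta_j(w)$ and, for large $j$, $n_j=\mathbf n(s_j)$. Since $s_{j+1}\in\theta_j(Q)$, Lemma~\ref{entry} gives
\begin{equation}\label{linear}
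n_j\le Cj+O(1).
\end{equation}

(1) Suppose that $d^{n_j}M_j\to0$ along a subsequence. By \eqref{invariance} and Lemma~\ref{normal}, we may assume that $a_{n_j}\circ\theta_j$ converges to a map $\psi$ with $\psi^*\mu=0$. Then $\psi$ is constant or omits $J(f_{t_*})$. As $\psi(w)\in\overline P$, we get $\psi(\D)\subset\cB_{t_*}$. But $t_*\in\theta_j(E)$, so $a_{n_j}(t_*)\in\cB_{t_*}$ for some $j$. This contradicts $t_*\notin\Omega$. Hence $\liminf d^{n_j}M_j>0$, and the two lower bounds follow from \eqref{linear}. Finally $M_j\to0$ because $\mu_a$ has no atoms.

(2) Normality follows from Lemma~\ref{normal}. The measures $d^{m_j}\theta_j^*\mu_a$ converge weakly to $\psi^*\mu$. They have mass at most $1/2$, and their mass on the compact set $E$ is at least $d^{m_j}M_{j+1}\ge\kappa/(2d)$.

(3) Write $R=f_{t_*}$. By (T2) we have $\psi^*\mu(V)=0$, so $\psi(V)$ lies in a Fatou component of $R$. Suppose that this component is not part of $\cB_{t_*}$. Let $Y$ be a compact neighborhood of $\psi(w)$ in it, and let $Y_\infty$ be the closure of the forward orbit of $Y$. Then $Y_\infty$ is disjoint from $\cB_{t_*}$, so $\dist(Y_\infty,P)>0$.

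Choose $r<1$ with $|s_j-t_*|=O(r^j)$, and choose $\eps>0$ with $e^{\eps C}r<1$. By Sullivan's theorem and the classification of periodic Fatou components, the sets $R^k(Y)$ either converge to an attracting or parabolic cycle, or eventually stay in a compact subset of a cycle of rotation domains. In each case $\sup_{Y_\infty}\|DR^k\|$ grows subexponentially. Fix $k$ and $\eta>0$ such that $\|DR^k\|<e^{\eps k}$ on the $\eta$-neighborhood of $Y_\infty$. Let $K$ satisfy $\dist(f_s^k,R^k)\le K|s-t_*|$ on $\P^1$ for $s\in U_*$. By induction on $i$, for $y\in Y_\infty$ we have
$$\dist\big(f_s^{ki}(y),R^{ki}(y)\big)\le K\,i\,e^{\eps ki}\,|s-t_*|,$$
provided the right-hand side is less than $\eta$.

Take $s=s_j$, $y=\psi_j(w)\in Y$ and $i=\lceil n_j/k\rceil$, with $j$ large in the given subsequence. By \eqref{linear}, the right-hand side tends to $0$. However, $f_s^{ki}(y)=a_{m_j+ki}(s_j)$ lies in $P$, while $R^{ki}(y)$ lies in $Y_\infty$. This is a contradiction.
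\end{proof}

\begin{lemma}\label{kernel}
Let $(\theta_j)$ be a telescope for $W$. Suppose that, along a subsequence and for some integers $k_j\ge0$, the maps $a_{k_j}\circ\theta_j$ converge to a non-constant map $\psi$ with $\psi(w)\in\cB_{t_*}$. Let $A$ be the component of $\psi^{-1}(\cB_{t_*})$ containing $w$. Then $A$ is the largest domain containing $w$ each of whose compact subsets is mapped into $W$ by $\theta_j$, for all large $j$ in the subsequence. In particular, $A$ depends only on $W$, the telescope and the subsequence.
\end{lemma}

\begin{proof}
The set $\{(t,z):z\in\cB_t\}$ is open. So a compact connected subset of $A$ containing $w$ is eventually mapped into $\Omega$, and hence into $W$. Conversely, let $A'$ be a domain with the stated property. Then $\psi^*\mu_{f_{t_*}}(A')=0$ by \eqref{invariance}. Thus $\psi(A')$ lies in the Fatou component of $\psi(w)$, and $A'\subset A$.
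\end{proof}

\subsection{Horseshoes on the boundary of a basin}

Let $R$ be a rational map of degree $d$ with an attracting basin $\cB$. Przytycki and Zdunik \cite{PZ} proved that accessible periodic points are dense in the boundary of an immediate basin. We need a version which keeps track of the local component from which the points are accessed.

Let $\phi:\D\to\P^1$ be holomorphic with $\phi(\frac12)\in\cB$, and let $A_\phi$ be the component of $\phi^{-1}(\cB)$ containing $\frac12$. We say that $\phi$ \emph{covers} a window $(D,w)$ if there is a holomorphic map $\chi$ from a neighborhood of $\overline D$ to $\D$ with $\phi\circ\chi=\id$ and $\chi(w)\in A_\phi$. This is an open condition on $\phi$.

\begin{lemma}\label{cover}
If the image of $\phi$ meets $J(R)$, then $\D\cap\partial A_\phi$ has an accumulation point in $\D$, and $\phi$ covers some window.
\end{lemma}

\begin{proof}
If there were no accumulation point, then $A_\phi$ would be the complement of a discrete subset of $\D$. The non-empty set $\phi^{-1}(J(R))$ would be discrete, which is impossible since $J(R)$ is perfect. So $\D\cap\partial A_\phi$ contains a point $z_0$ which is not critical for $\phi$. A small disk $D$ around $\phi(z_0)\in J(R)$, with a suitable point $w\in D$, is the required window.
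\end{proof}

\begin{prop}\label{horseshoe}
Every window contains a copy of a window which carries a horseshoe.
\end{prop}

\begin{proof}
Take $E,V,Q$ as in \eqref{tangent}. Let $C$ be the constant of Lemma~\ref{entry} for the constant family $R$, and put $\kappa=d^{-C}/2$. Let $\mathcal F$ be the set of holomorphic maps $\phi:\D\to\P^1$ such that
$$\phi^*\mu_R(\D)\le\tfrac12,\qquad\phi^*\mu_R(E)\ge\kappa/(2d),\qquad\phi(V)\subset\cB.$$
This family is normal by Lemma~\ref{normal}. A limit $\phi$ satisfies the two inequalities and has $\phi^*\mu_R(V)=0$. So $\phi(V)$ lies in a Fatou component meeting $\overline\cB$, and hence in $\cB$. Therefore $\mathcal F$ is compact. By Lemma~\ref{cover}, there is a finite list of windows such that every map in some neighborhood of $\mathcal F$ covers one of them.

Let $(D,w)$ be any window. Then $A(D,w)\neq D$ is a capture component of the pair $(R,\id)$ over $D$. Apply Proposition~\ref{zoom} to a telescope of the form \eqref{tangent}. A subsequence of $R^{m_j}\circ\theta_j$ converges to an element of $\mathcal F$. So some $R^{m_j}\circ\theta_j$ covers a window in the list, and $\theta_j\circ\chi$ is a copy of that window in $(D,w)$.

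By Lemma~\ref{cover}, the set $D\cap\partial A(D,w)$ has at least two points. Small disks around them give two copies of windows in $(D,w)$, of exponent $0$, with disjoint closures. Hence every window contains two copies of listed windows whose images have disjoint closures.

Choosing two such copies in each listed window, we obtain a finite directed graph with two edges leaving each vertex. From any vertex we can reach a strongly connected component which no edge leaves. At a vertex of this component, both outgoing edges extend to cycles. So the corresponding window has two copies $\alpha,\alpha'$ of itself whose images have disjoint closures. Take $\alpha_0=\alpha\circ\alpha'$ and $\alpha_1=\alpha'\circ\alpha$.
\end{proof}

\subsection{Passing to the parameter space}\label{cantor proof}

\begin{proof}[Proof of Theorem~\ref{cantor}]
Let $(\vartheta_j)$ be a telescope of the form \eqref{tangent}, with center $t_1$. By Proposition~\ref{zoom}, a subsequence of $a_{m_j}\circ\vartheta_j$ converges to a map $\phi$ to which Lemma~\ref{cover} applies, with $R=f_{t_1}$. By Proposition~\ref{horseshoe}, there are a horseshoe $(D,w,\alpha_0,\alpha_1)$ for $f_{t_1}$, of some exponent $N$, an integer $k\geq0$, and a holomorphic map $\chi:D\to\D$ with
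$$f_{t_1}^k\circ\phi\circ\chi=\id,\qquad\chi(w)\in A_\phi.$$

Shrink $D$ slightly, so that it still contains the closures of the images of the $\alpha_i$, as well as paths in $\cB_{t_1}$ from $w$ to $\alpha_0(w)$ and $\alpha_1(w)$. Normalize the new disk to be $\D$. The maps $\chi$ and $\alpha_i$ are now defined near $\overline\D$. Let $V\Subset\D\cap\cB_{t_1}$ be a connected neighborhood of the two paths.

For $t$ in a small disk $U_1$ around $t_1$, the maps $\alpha_i$ continue holomorphically to branches $\alpha_{i,t}$ of $f_t^{-N}$. If $U_1$ is small enough, there are disjoint compact sets $E_0,E_1\subset\D$ and a compact set $Q\subset V$ containing $w$ such that
$$\alpha_{i,t}(\D)\subset E_i,\qquad\alpha_{i,t}(w)\in Q,\qquad V\subset\cB_t\qquad(t\in U_1).$$
So $(\D,w,\alpha_{0,t},\alpha_{1,t})$ is a horseshoe for $f_t$.

Fix a large $j$ in the subsequence and put $n=m_j+k$. Then $a_n\circ\vartheta_j$ has an inverse branch $\chi'$ on $\D$ close to $\chi$. The map $\theta_0=\vartheta_j\circ\chi'$ takes values in $U_1$ and satisfies $a_n\circ\theta_0=\id$. By Lemma~\ref{kernel}, $\theta_0(w)\in W$.

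Now fix $u$, and suppose that $\theta_j:\D\to U_1$ satisfies $a_{n+Nj}\circ\theta_j=\id$. For $z\in\D$, the map $\zeta\mapsto\alpha_{u_j,\theta_j(\zeta)}(z)$ sends $\D$ into a compact subset of itself. It has a unique fixed point $\beta_j(z)$, which is attracting and so depends holomorphically on $z$. With $\theta_{j+1}=\theta_j\circ\beta_j$, we have
\begin{equation}\label{beta}
\beta_j(z)=\alpha_{u_j,\theta_{j+1}(z)}(z).
\end{equation}
It follows that $a_{n+N(j+1)}\circ\theta_{j+1}=\id$. In particular, every $\theta_j$ is injective.

Condition (T1) holds with $E=E_0\cup E_1$. Since $V\subset\cB_t$ on $U_1$, the connected sets $\theta_j(V)$ lie in $\Omega$. Each meets the next, and $\theta_0(w)\in W$; this gives (T2).

Let $t_u$ be the common point of the sets $\theta_j(\D)$, and put $x_j=\theta_j^{-1}(t_u)=a_{n+Nj}(t_u)$. By \eqref{beta}, $x_j=\alpha_{u_j,t_u}(x_{j+1})\in E_{u_j}$. Thus $t_u$ determines $u$. Also the derivative of $f_{t_u}^{Nj}$ at $x_0$ tends to infinity, so $x_0\in J(f_{t_u})$, and (T3) holds. Finally, \eqref{beta} shows that $\beta_j-\alpha_{u_j,t_u}\to0$ uniformly.
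\end{proof}

\section{Local maps between attracting basins}

In this section $f$ and $g$ are single rational maps with attracting basins $\cB$ and $\cB'$, and $J(f)$ is not smooth. We fix a horseshoe $(\D,w,\alpha_0,\alpha_1)$ of exponent $N$ for $f$, and we put
$$A=A(\D,w),\qquad X=\D\cap\partial A\subset J(f).$$
Then $\alpha_i(A)\subset A$ and $\alpha_i(X)\subset X$. For a finite word $v=v_0\cdots v_{j-1}$, write $\alpha_v=\alpha_{v_0}\circ\cdots\circ\alpha_{v_{j-1}}$. For $u\in\{0,1\}^\N$, the sets $\alpha_{u_0\cdots u_{j-1}}(\D)$ shrink to a point of $X$, the point with \emph{itinerary} $u$. These points form a Cantor set.

A holomorphic map $\sigma:\D\to\P^1$ is \emph{admissible} if $A$ is a component of $\sigma^{-1}(\cB')$. Equivalently, $\sigma(A)\subset\cB'$ and $\sigma(X)\subset J(g)$. If $\sigma$ is admissible, then it is non-constant, and $g\circ\sigma$ and $\sigma\circ\alpha_i$ are admissible.

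\begin{theorem}\label{admissible}
Let $\sigma$ be admissible.
\begin{itemize}
\item[(1)] If admissible maps $\sigma_k$ converge to $\sigma$, then $\sigma_k=\sigma$ for large $k$.
\item[(2)] There are integers $k,l\ge0$ and an irreducible curve $Z$, invariant under some $f^n\times g^m$ with $n,m\geq1$, such that $(f^k(z),g^l(\sigma(z)))\in Z$ for all $z\in\D$. In particular, $\sigma^*\mu_g$ is a positive multiple of $\mu_f|_\D$.
\end{itemize}
\end{theorem}

\subsection{Conjugacies between horseshoes}

We first treat maps which satisfy two functional equations. The method is that of \cite{BE,Inou}.

\begin{lemma}\label{algebraic}
Let $v\ne v'$ be words of the same length $j$, and put $n=Nj$. Let $\tau:\D\to\P^1$ be a non-constant holomorphic map such that, for some $m\ge0$,
$$g^m\circ\tau\circ\alpha_v=g^m\circ\tau\circ\alpha_{v'}=\tau .$$
Then $m\ge1$, and the graph of $\tau$ lies in an irreducible algebraic curve which is invariant under $F=f^n\times g^m$.
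\end{lemma}

\begin{proof}
Since $\alpha_v$ is a contraction, $m=0$ would make $\tau$ constant. Let $\ell:\D\to\C$ be the injective Koenigs coordinate of $\alpha_v$, so that $\ell\circ\alpha_v=\ell/\lambda$ with $|\lambda|>1$. The map $\Phi=(\id,\tau)\circ\ell^{-1}$ satisfies $\Phi(\lambda z)=F(\Phi(z))$ near $0$. This equation extends it to $\C$.

The irreducible germs of analytic curves in $\P^1\times\P^1$ form a Hausdorff complex manifold of dimension $1$, with local normalizations as charts. The map $\Phi$ lifts to this manifold. The image $S$ of the lift is a connected Riemann surface, and it is not hyperbolic. As $F$ is finite, it induces a surjective holomorphic map $h:S\to S$ whose fibers have at most $\deg F$ points. For $x\in\D$, the germs of the graph of $\tau$ over $\alpha_v(x)$ and $\alpha_{v'}(x)$ have the same image. So $h$ is not injective.

If $S$ is compact, its image in $\P^1\times\P^1$ is the required curve. Otherwise $S$ is $\C$ or $\C^*$, and it suffices to extend the two projections $S\to\P^1$ across the punctures. By Picard's theorem, $h$ extends to a rational map, of degree at least $2$. The set of punctures is backward invariant, so each puncture is a superattracting fixed point of $h^2$.

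Let $\pi$ be the first projection; the second is treated in the same way. Put $R=f^{2n}$. In a B\"ottcher coordinate at a puncture we have $\pi(z^K)=R(\pi(z))$ on $0<|z|<\eps$, for some $K\ge2$. Hence
\begin{equation}\label{roots}
R^i(\pi(\zeta z))=R^i(\pi(z))\qquad\text{whenever }\zeta^{K^i}=1 .
\end{equation}
Let $\mathcal O$ be the set of points whose orbit under $f$ lands on the attracting cycle. It is a discrete subset of $\cB$. If $\pi(z_0)\in\mathcal O$, then by \eqref{roots} the map $\pi$ takes the value $\pi(z_0)$ on a sequence tending to $z_0$. This is impossible, since $\pi$ is not constant. Thus $\pi$ omits $\mathcal O$ on the punctured disk.

If $\mathcal O$ has at least three points, we conclude by Picard's theorem. If not, we may assume that $R$ is a polynomial and that $\pi$ omits $\infty$. By \eqref{roots}, the continuous subharmonic function $G_R\circ\pi$ is radial. It is therefore a convex function of $\log|z|$, and it has a limit in $[0,\infty]$ as $z\to0$. So $\pi$ is bounded near $0$ or tends to $\infty$, and in both cases it extends.
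\end{proof}

\subsection{Admissible maps are isolated and algebraic}

\begin{proof}[Proof of Theorem~\ref{admissible}(1)]
Suppose that $\sigma_k\to\sigma$ with $\sigma_k\neq\sigma$. Some point of the Cantor set is not critical for $\sigma$. After composing all maps with a suitable $\alpha_v$, we may therefore assume that $\sigma$ is injective. The maps $h_k=\sigma^{-1}\circ\sigma_k$ are defined on any given compact subset of $\D$ for large $k$. They converge to the identity, differ from it, and satisfy
\begin{equation}\label{sides}
h_k(X)\cap A=\emptyset,\qquad h_k(A)\cap X=\emptyset
\end{equation}
where they are defined. Property \eqref{sides} passes to the conjugates $\alpha_v^{-1}\circ h_k\circ\alpha_v$.

Let $p\in X$ be the fixed point of $\alpha_0$. Let $\ell$ be its Koenigs coordinate, with $\ell\circ\alpha_0=\ell/\lambda$. Let $L:\C\to\P^1$ be the extension of $\ell^{-1}$ satisfying $L(\lambda z)=f^N(L(z))$.

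We may assume that $h_k(p)\ne p$ for all $k$. Indeed, suppose instead that $h_k(p)=p$ for all large $k$. In the coordinate $\ell$ we then have $|h_k(z)-z|\le\eps_k|z|$ on a fixed disk around $0$, with $\eps_k\to0$. Since $h_k\ne\id$, there is $i_k\ge k$ such that $h_k$ does not fix $\alpha_0^{i_k}(\alpha_1(p))$. The conjugates of $h_k$ by $\alpha_0^{i_k}\circ\alpha_1$ converge to the identity and do not fix $p$, so we use them instead.

Consider the increasing unions
$$\tilde A=\bigcup_{i\geq0}\lambda^i\ell(A),\qquad\tilde X=\bigcup_{i\geq0}\lambda^i\ell(X).$$
The set $\tilde A$ is a domain with $\lambda\tilde A=\tilde A$. We have $L(\tilde A)\subset\cB$ and $L(\tilde X)\subset J(f)$, so $0\in\tilde X\subset\partial\tilde A$. In fact $\tilde X$ is dense in $\partial\tilde A$. To see this, take $z\in\tilde A$ and a nearest point $z'\in\partial\tilde A$. For large $i$, the segment $\lambda^{-i}[z,z']$ lies in $\ell(\D)$ and starts in $\ell(A)$. Apart from its other endpoint, it is mapped into $\cB$ by $L$, and so it lies in $\ell(A)$. Hence $z'\in\tilde X$, and such points $z'$ are dense in $\partial\tilde A$.

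Fix $\eps>0$ such that $\tilde A+c$ meets $\tilde A$ whenever $|c|\le\eps$. Writing $h_k$ in the coordinate $\ell$, choose $n_k\to\infty$ with $\eps/|\lambda|<|\lambda^{n_k}h_k(0)|\le\eps$. Since $h_k'\to1$ near $0$, a subsequence of $\lambda^{n_k}h_k(\lambda^{-n_k}z)$ converges on $\C$ to a translation $z+c$ with $0<|c|\le\eps$. By \eqref{sides} and Hurwitz's theorem, the sets $\tilde X+c$ and $\tilde X-c$ are disjoint from $\tilde A$. So the connected open sets $\tilde A\pm c$ meet $\tilde A$ but not $\partial\tilde A$. It follows that $\tilde A+c=\tilde A$.

The translations preserving $\tilde A$ form a closed group containing every $\lambda^{-i}c$. This group therefore contains a real line, and $\tilde A$ is a strip or a half-plane. As $\lambda\tilde A=\tilde A$ and $0\in\partial\tilde A$, we may rotate $\ell$ so that $\tilde A$ is the upper half-plane. Then $L(\R)\subset J(f)$ and $\ell(X)\subset\R$.

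It remains to control the lower half-plane. Put $\bar f(z)=\overline{f(\bar z)}$, and define a holomorphic map on $\D$ by
$$\tau(z)=\overline{L\big(\overline{\ell(z)}\big)}.$$
For $z\in X$ we have $\tau(z)=\bar z$. Hence $\bar f^N\circ\tau\circ\alpha_i=\tau$ on $X$, and so on $\D$, for $i=0,1$. Lemmas~\ref{algebraic} and \ref{curve}, applied to $f$ and $\bar f$, give $\tau^{-1}(J(\bar f))=J(f)\cap\D$. If $\operatorname{Im}\ell(z)<0$, then $\overline{\tau(z)}\in\cB$, so $z\notin J(f)$. Therefore $J(f)\cap\D=\ell^{-1}(\R)$. By Fatou's theorem $J(f)$ is smooth, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{admissible}(2)]
The pairs $(f,\id)$ and $(g,\sigma)$ over $\D$, whose families are constant, have the common capture component $A$. Fix a sequence $u\in\{0,1\}^\N$ which is not eventually periodic. The maps $\theta_j=\alpha_{u_0\cdots u_{j-1}}$ form a telescope for $A$, with $V=A$.

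By Proposition~\ref{zoom}, a subsequence of the admissible maps $\psi_j=g^{m_j}\circ\sigma\circ\theta_j$ converges to a non-constant map $\tau$ with $\tau(w)\in\cB'$. Since $f^{Nj}\circ\theta_j=\id$, Lemma~\ref{kernel}, applied to both pairs, shows that $\tau$ is admissible. By part (1), $\psi_j=\tau$ for infinitely many indices $j_1<j_2<\cdots$.

Let $v_i$ be the word $u_{j_i}\cdots u_{j_{i+1}-1}$, and put $l_i=m_{j_{i+1}}-m_{j_i}\geq0$. Then $g^{l_i}\circ\tau\circ\alpha_{v_i}=\tau$. If all the words $v_i$ commuted, they would be powers of one word, and $u$ would be eventually periodic. So $v_iv_{i'}\ne v_{i'}v_i$ for some $i,i'$. Lemma~\ref{algebraic} applies to these two words with $m=l_i+l_{i'}$. It gives an invariant curve $Z$ containing the graph of $\tau$.

With $k=Nj_1$ and $l=m_{j_1}$, we have $(f^k(z),g^l(\sigma(z)))\in Z$ for $z\in\theta_{j_1}(\D)$, and hence for all $z\in\D$. The assertion about measures follows from Lemma~\ref{curve}.
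\end{proof}

\section{Two pairs with a common capture component}

In this section we prove Theorem~\ref{capture}. We begin with individual parameters in a one-dimensional family.

\begin{prop}\label{landing}
Let $(f,a)$ and $(g,b)$ be pairs of degrees $d$ and $\delta$ over a disk $U$, with a common capture component $W\neq U$. There is an uncountable set of parameters $t\in U\cap\partial W$ with the following property. If $J(f_t)$ is not smooth, then for some $n',m'\geq1$ with $d^{n'}=\delta^{m'}$, the orbit of $(a(t),b(t))$ under $f_t^{n'}\times g_t^{m'}$ lies on an algebraic curve.
\end{prop}

\begin{proof}
Let $u\in\{0,1\}^\N$ be such that the closure of its orbit under the shift contains no eventually periodic sequence. There are uncountably many such $u$, for example the Sturmian sequences. Apply Theorem~\ref{cantor} to $(f,a)$, put $t=t_u$, and assume that $J(f_t)$ is not smooth.

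The sequence $(\theta_j)$ is a telescope for $W$, so Proposition~\ref{zoom} applies to $(g,b)$ as well. Put $M_j=\mu_b(\theta_j(\D))$ and $\psi_j=b_{m_j}\circ\theta_j$, as in that proposition. By Proposition~\ref{zoom}(3), and by Lemma~\ref{kernel} applied to both pairs, every non-constant limit of $(\psi_j)$ is admissible for $f_t$ and $g_t$.

\emph{Step 1: all limits are non-constant.} Choose $\kappa>0$ smaller than $\limsup M_{j+1}/M_j$, and smaller than each of the four numbers $\mu_{f_t}(\alpha_i(\alpha_{i'}(\D)))$. Call $j$ \emph{good} if $M_{j+1}\ge\kappa M_j$. There are infinitely many good indices.

Suppose that infinitely many good $j$ are followed by an index which is not good. Along a subsequence of these, $(u_j,u_{j+1})=(i,i')$ is constant and $\psi_j$ converges to an admissible map. By Theorem~\ref{admissible}(2), the measures $\nu_j=\delta^{m_j}\theta_j^*\mu_b$ converge weakly to $c\mu_{f_t}|_\D$, for some $c>0$. Since $\beta_j(\D)\subset E$ and $\beta_j\circ\beta_{j+1}\to\alpha_i\circ\alpha_{i'}$, we get
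$$\liminf\frac{M_{j+2}}{M_{j+1}}=\liminf\frac{\nu_j(\beta_j(\beta_{j+1}(\D)))}{\nu_j(\beta_j(\D))}\ge\frac{\mu_{f_t}(\alpha_i(\alpha_{i'}(\D)))}{\mu_{f_t}(E)}>\kappa,$$
a contradiction. So all large $j$ are good. Hence every limit of $(\psi_j)$ is non-constant, and the integers $l_j=m_{j+1}-m_j\ge0$ are bounded.

\emph{Step 2: there are finitely many limits.} The set $\Sigma$ of limits of $(\psi_j)$ is compact and consists of admissible maps. By Theorem~\ref{admissible}(1), it is finite. Choose $\sigma_j\in\Sigma$ such that $\dist(\psi_j,\sigma_j)\to0$ locally uniformly. We have
$$\psi_{j+1}(z)=g^{l_j}_{\theta_{j+1}(z)}\big(\psi_j(\beta_j(z))\big).$$
So the distance between $\sigma_{j+1}$ and $g_t^{l_j}\circ\sigma_j\circ\alpha_{u_j}$ tends to $0$. Both maps range over finite sets, and therefore
\begin{equation}\label{transition}
\sigma_{j+1}=g_t^{l_j}\circ\sigma_j\circ\alpha_{u_j}\qquad\text{for all large $j$}.
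\end{equation}

Put $x_j=a_{n+Nj}(t)=\theta_j^{-1}(t)\in E$ and $y_j=b_{m_j}(t)=\psi_j(x_j)$. Then
$$x_j=\alpha_{u_j}(x_{j+1}),\qquad y_{j+1}=g_t^{l_j}(y_j),\qquad\dist(y_j,\sigma_j(x_j))\to0.$$

\emph{Step 3: $\liminf\|D\sigma_j(x_j)\|>0$.} If not, there is a subsequence along which $\sigma_j=\sigma$ is fixed, the shifts $(u_{j+i})_{i\ge0}$ converge to some $u'$, and $x_j$ converges to a critical point $x$ of $\sigma$. The point $x$ has itinerary $u'$. By \eqref{transition}, for each $i$ the set $\Sigma$ contains a map of the form $g_t^l\circ\sigma\circ\alpha_{u'_0\cdots u'_{i-1}}$. This map has a critical point at $f_t^{Ni}(x)\in E$. But the elements of $\Sigma$ have only finitely many critical points in $E$. So $x$ is preperiodic and $u'$ is eventually periodic, contrary to the choice of $u$.

\emph{Step 4: conclusion.} By Step 3 and the finiteness of $\Sigma$, for large $j$ the map $\sigma_j$ is injective on a disk of fixed radius around $x_j$, and the image contains a disk of fixed radius around $\sigma_j(x_j)$. Hence $y_j=\sigma_j(x_j')$ for points $x_j'$ with $x_j'-x_j\to0$.

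For large $j$ we can write $x_j'=\alpha_{u_j}(x'')$ with $x''$ close to $x_{j+1}$. By \eqref{transition}, $\sigma_{j+1}(x'')=g_t^{l_j}(y_j)=y_{j+1}$, so $x''=x'_{j+1}$. Thus $x_j'=\alpha_{u_j}(x'_{j+1})$ for all large $j$. The points $x_j'$ and $x_j$ then have the same itinerary, so they are equal.

We have shown that $b_{m_j}(t)=\sigma_j(a_{n+Nj}(t))$ for large $j$. By Theorem~\ref{admissible}(2), some point $(a_k(t),b_l(t))$ lies on a curve $Z$ which dominates both factors and is invariant under some $f_t^{n'}\times g_t^{m'}$. Lemma~\ref{curve} gives $d^{n'}=\delta^{m'}$. The orbit of $(a(t),b(t))$ lies on the curve $(f_t^k\times g_t^l)^{-1}(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{capture}]
For $n,m,q\ge1$ with $d^n=\delta^m$, let $\mathcal E_{n,m,q}$ be the set of $t\in\Lambda$ such that the points $(a_{nj}(t),b_{mj}(t))$, $j\ge0$, lie on a curve of bidegree $(q,q)$. This is an analytic set. Indeed, it is defined by the vanishing of the minors of order $(q+1)^2$ of the matrix which evaluates the monomials of bidegree $(q,q)$ at these points. We must show that one of these sets equals $\Lambda$.

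Suppose not. Take a coordinate ball in $U$ centered at a point $t_0\in\partial W$. In this ball choose $t'\in W$ outside all the sets $\mathcal E_{n,m,q}$, and outside the analytic sets in the hypothesis. The line through $t_0$ and $t'$ cuts out a disk $\Delta$ which meets the union of all these sets in a countable set.

The component $W'$ of $W\cap\Delta$ containing $t'$ is a common capture component of the restricted pairs. It does not contain $t_0$, and its boundary in $\Delta$ lies in $\partial W$. By Proposition~\ref{landing}, uncountably many points of $\Delta$ lie in $\bigcup\mathcal E_{n,m,q}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{marked}]
Let $U$ be a small ball around the given point. Any component of $U\setminus\cM(f,a)$ is a capture component of both pairs, for the fixed point $\infty$. The parameters at which $f_t$ is conjugate to $z^d$ or $\pm T_d$ form a proper analytic subset. So Theorem~\ref{capture} applies.
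\end{proof}

The next lemma passes from a relation between critical points to a relation between the families.

\begin{lemma}\label{global}
Let $f$ and $g$ be holomorphic families of rational maps over $\Lambda$. Let $c$ and $c'$ be critical points of $f$ and $g$, marked over a ball $U\subset\Lambda$. If the pairs $(f,c)$ and $(g,c')$ over $U$ satisfy the hypotheses of Theorem~\ref{capture}, then $f_t$ and $g_t$ are intertwined for very general $t\in\Lambda$.
\end{lemma}

\begin{proof}
Consider the analytic set of triples $(t,x,y)$ such that $x$ is critical for $f_t$ and $y$ is critical for $g_t$. Let $\Lambda'$ be the irreducible component containing the graph of $(c,c')$. It is finite and surjective over $\Lambda$. By Theorem~\ref{capture}, there are $n,m,q$ such that the orbit of $(x,y)$ under $f_t^n\times g_t^m$ lies on a curve of bidegree $(q,q)$ at every point of this graph. The condition is analytic, so it holds on all of $\Lambda'$.

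Neither $c$ nor $c'$ is persistently preperiodic. Otherwise one of its iterates would lie on the attracting cycle throughout $W$, and hence throughout $U$, giving $W=U$. So over a very general $t$ there is a point of $\Lambda'$ at which both $x$ and $y$ have infinite orbits. The Zariski closure of the orbit of $(x,y)$ then has dimension $1$. Each of its one-dimensional components dominates both factors and is mapped onto another one by $f_t^n\times g_t^m$. One of them is periodic.
\end{proof}

\begin{cor}\label{hyperbolic}
Let $f$ and $g$ be holomorphic families of rational maps over $\Lambda$, and let $U\subset\Lambda$ be open. Let $H$ be a component of the set of hyperbolic parameters in $U$ for both families. Suppose that at some $t_0\in U\cap\partial H$ neither map has an indifferent cycle, and that $J(f_{t_0})$ is not contained in a circle. Then $f_t$ and $g_t$ are intertwined for very general $t\in\Lambda$.
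\end{cor}

\begin{proof}
Let $p$ bound the periods of the attracting cycles of both families on $H$. On a small ball $U'$ around $t_0$, no cycle of period at most $p$ is indifferent, and $J(f_t)$ is not contained in a circle. The attracting cycles of period at most $p$ then move holomorphically over $U'$.

Let $\mathcal D$ be a proper analytic subset off which all critical points can be marked locally. If $U'\cap\partial H$ were contained in $\mathcal D$, we would have $U'\setminus\mathcal D\subset H$. Then $f$ would be stable, and so hyperbolic, on all of $U'$, which is false at $t_0$.

So we can choose $t_1\in(U'\cap\partial H)\setminus\mathcal D$ maximizing the total number of critical points attracted to these cycles. Neither $f_{t_1}$ nor $g_{t_1}$ is hyperbolic, so they have critical points $c$ and $c'$ which are not attracted. By maximality, on a small ball $U''$ around $t_1$, these points are not attracted at any parameter of $\partial H$. Hence every component of $H\cap U''$ is a capture component in $U''$ of both $(f,c)$ and $(g,c')$. Apply Lemma~\ref{global}.
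\end{proof}

\section{Proof of the main theorem}

We return to polynomials. Two families with the same bifurcation locus might, a priori, have their escaping parameters on opposite sides of it. To exclude this, we show that the closure of the escape locus surrounds some bifurcation parameters.

\begin{lemma}\label{sector}
Let $f$ be a family of monic polynomials of degree $d$ over a disk $U$, with marked critical points and $\Bif(f)\ne\emptyset$. Then there are a parameter $t_1\in\Bif(f)$ and bounded Jordan domains $S_t$, for $t$ near $t_1$, whose boundary curves move continuously, such that:
\begin{itemize}
\item[(1)] $S_{t_1}$ meets $J(f_{t_1})$, and $\overline{S_{t_1}}$ omits a finite critical value of $f_{t_1}$;
\item[(2)] every point of $\partial S_t$ escapes under $f_t$, except possibly for one repelling periodic point $p(t)$, which depends holomorphically on $t$.
\end{itemize}
\end{lemma}

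\begin{proof}
Suppose first that a critical point escapes at some $t_1\in\Bif(f)$. Then we take for $S_t$ a fixed component of $\{G_{f_{t_1}}<\eps\}$, where $\eps$ is a small regular value. So we assume from now on that $J(f_t)$ is connected for all $t\in\Bif(f)$. We use the landing theorems for periodic external rays in \cite[\S18]{Milnor}.

Call an irreducible component of a curve $\{(t,z):f_t^k(z)=z\}$ \emph{parabolic} if $(f_t^k)'(z)\equiv1$ on it. Each such component projects onto $U$. Outside a countable set of parameters, these components are disjoint and contain all parabolic points of $f_t$. A polynomial has finitely many parabolic points. So there are finitely many parabolic components, and one value of $k$ serves for all of them.

By Montel's theorem, an active critical point is periodic at parameters accumulating on each point of its activity locus. Each period occurs on a discrete set, so the periods are unbounded. Fix $t_0\in U$. Choose such a period $n$ larger than $d^k$, and larger than the periods of the attracting cycles of $f_{t_0}$. On the corresponding irreducible curve of periodic points, the multiplier takes the value $0$, and over $t_0$ it has modulus at least $1$. Hence its image contains an arc of the unit circle. We can therefore choose $t_1\in\Bif(f)$, outside the countable set above, such that $f_{t_1}$ has an irrationally indifferent cycle of period $n$.

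The $d^n-1$ rays fixed by $f_{t_1}^n$ land at repelling or parabolic fixed points of $f_{t_1}^n$. Those landing at parabolic points are fixed by $f_{t_1}^k$, so at least $d^n-d^k$ of the rays land at repelling points. There are at most $d^n-n<d^n-d^k$ such points. Thus two periodic rays land at the same repelling periodic point $p$.

These rays and $p$ cut $\{G_{f_{t_1}}<1\}$ into two Jordan domains. Each of them meets the Julia set, since it contains the landing points of rays of other periods. Suppose that both closures contained all finite critical values. Then $p$ would be the only such value, and its unique preimage would be critical. This is impossible because $p$ is repelling. So one of the two domains satisfies (1). A periodic ray landing at a repelling point moves continuously, together with its landing point, under perturbation of the polynomial \cite[Appendix B]{GM}. This gives the domains $S_t$ and proves (2).
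\end{proof}

\begin{prop}\label{loop}
Under the hypotheses of Lemma~\ref{sector}, there are a marked critical point $c$ and an open set $O\Subset U$ such that $c$ is active at some point of $O$, and
$$\partial O\subset\overline{\{t\in U:\ G_{f_t}(c(t))>0\}}.$$
\end{prop}

\begin{proof}
Take $t_1$ and $S_t$ from Lemma~\ref{sector}, and let $c$ be a critical point which is active at $t_1$. By Zalcman's lemma, there are $s_k\to t_1$, $r_k\to0$ and $n_k$ such that $c_{n_k}(s_k+r_kz)$ converges to a non-constant entire function $\phi$.

Choose a bounded Jordan domain $D\supset\overline{S_{t_1}}$ which omits a finite critical value of $f_{t_1}$ and has none on its boundary. The components of $f_{t_1}^{-1}(D)$ are Jordan domains with disjoint closures. By the Riemann--Hurwitz formula there are at least two of them. Ahlfors' theorem then gives a bounded domain $I$ which $f_{t_1}\circ\phi$ maps properly onto $D$. For large $k$, put
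$$O=\{t\in s_k+r_kI:\ c_{n_k+1}(t)\in S_t\}.$$
This set is open, and its closure avoids $s_k+r_k\partial I$. So $c_{n_k+1}(t)\in\partial S_t$ for every $t\in\partial O$.

Being active at $t_1$, the point $c$ is not persistently preperiodic. It is therefore active at every parameter where it lands on a repelling cycle. At a point of $\partial O$, either $c$ escapes, or it lands on $p(t)$ and is active. This proves the inclusion.

Finally, $S_{t_1}$ contains a repelling periodic point of $f_{t_1}$; let $p'(t)$ be its continuation. By Hurwitz's theorem, for large $k$ the equation $c_{n_k+1}(t)=p'(t)$ has a solution in $O$, and $c$ is active there.
\end{proof}

We can now prove the results stated at the beginning of the article.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (3). By Lemma~\ref{curve}, $d$ and $\delta$ are multiplicatively dependent, and
\begin{equation}\label{lyap}
\Lyap(f_t)/\log d=\Lyap(g_t)/\log\delta
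\end{equation}
for very general $t$. By continuity this holds for all $t$. Applying $dd^c$ gives (2), and clearly (2) implies (1).

Now assume (1), and put $B=\Bif(f)\cap U$. The set $B$ is not contained in the proper analytic subset where distinct critical points of $f$, or of $g$, collide. Among the points of $B$ outside this subset, choose one which maximizes the total number of escaping critical points of $f$ and $g$. Replace $U$ by a small ball around it. We may assume that on $U$ both families are monic, that all critical points are marked, and that those which escape at the center escape everywhere.

Let $c_1,\dots,c_r$ and $c_1',\dots,c'_s$ be the remaining critical points of $f$ and $g$. Put
$$\Gamma_f(t)=\sum_iG_{f_t}(c_i(t)),\qquad\Gamma_g(t)=\sum_jG_{g_t}(c'_j(t)).$$
By maximality, both functions vanish on $B$. Since $B$ is the union of the activity loci of the $c_i$, and also of the $c_j'$, we obtain
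\begin{equation}\label{boundaries}
B=\partial\{\Gamma_f>0\}=\partial\{\Gamma_g>0\}\quad\text{in }U.
\end{equation}

We claim that $\Gamma_f$ and $\Gamma_g$ are both positive at some point. Suppose instead that $\Gamma_f\Gamma_g\equiv0$.

We first reduce to dimension one. Choose a complex line meeting both $\{\Gamma_f>0\}$ and $\{\Gamma_g>0\}$. Nearby parallel lines also meet both sets. For a residual set of parallel lines, taking the closure of a given open set commutes with intersecting it with the line. Indeed, let $\mathcal G\subset\C^{k-1}\times\C$ be open. For $Y$ in a countable basis of $\C$, let $P_Y$ be the open set of $x\in\C^{k-1}$ such that $\{x\}\times Y$ meets $\mathcal G$. Then the property holds for all $x$ outside the nowhere dense sets $\partial P_Y$. Restricting to such a line, we may assume that $U$ is a disk on which \eqref{boundaries} holds, with $B\ne\emptyset$. The set $B$ is then the bifurcation locus of the restriction of $f$.

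Let $c$ and $O$ be given by Proposition~\ref{loop}. Since $c$ is active somewhere, it is one of the $c_i$. So $\partial O$ lies in the closure of $\{\Gamma_f>0\}$, where $\Gamma_g$ vanishes. By the maximum principle, $\Gamma_g=0$ on $O$. But $O$ meets $B=\partial\{\Gamma_g>0\}$. This contradiction proves the claim.

We return to the ball $U$. By the claim, there is a parameter $t'\in U\setminus B$ at which some $c_i$ and some $c_j'$ both escape. The set where $c_i$ escapes is disjoint from $B$, and its boundary in $U$ lies in $B$. So it is a union of components of $U\setminus B$, and the same holds for $c'_j$. Hence the component $W$ of $U\setminus B$ containing $t'$ is a capture component of both $(f,c_i)$ and $(g,c_j')$, and $W\ne U$. Since $f$ is not stable, the parameters at which $f_t$ is conjugate to $z^d$ or $\pm T_d$ form a proper analytic subset. Lemma~\ref{global} now gives (3).
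\end{proof}

\begin{proof}[Proof of Corollary~\ref{moduli}]
The families $P\mapsto P$ and $P\mapsto\sigma(P)$ over $U$ have the same non-empty bifurcation locus. By Theorem~\ref{main}, $P$ and $\sigma(P)$ are intertwined for very general $P\in U$. As $\sigma$ is a biholomorphism onto its image, for very general $P$ both polynomials lie in the Zariski open set of Theorem~\ref{generic}. They are then conjugate. An affine conjugacy between monic centered polynomials has the form $z\mapsto\zeta z$ with $\zeta^{d-1}=1$. So finitely many analytic sets, one for each $\zeta$, cover a dense subset of $U$. One of them equals $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{not julia}]
Suppose that such a conformal map exists. The piece of the Julia set contains a repelling periodic point. Transporting the inverse branch which fixes it, we obtain a parameter disk $D$ and an injective holomorphic contraction $\alpha:D\to D$. Its fixed point $t_0$ lies in $\Bif(f)$, and $\alpha^{-1}(\Bif(f))=D\cap\Bif(f)$.

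Theorem~\ref{main} applies to the families $f_t$ and $f_{\alpha(t)}$ over $D$. By \eqref{lyap}, $\Lyap(f_t)=\Lyap(f_{\alpha(t)})$ on $D$. Iterating $\alpha$, we find that $\Lyap(f_t)=\Lyap(f_{t_0})$ for all $t\in D$. This contradicts $t_0\in\Bif(f)$.
\end{proof}

\end{document}
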